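\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\bL}{\bar L}
\newcommand{\bD}{\bar D}

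\begin{document}

\title{Modularity of optimal recursive towers of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q\geq 5$ be odd. We prove that every recursive tower of curves over
$\F_{q^2}$ which attains the Drinfeld--Vladut bound is modular. Up to
finite covers, the recursion is the reduction of a Hecke correspondence
on a classical modular curve, a Shimura curve, a Drinfeld modular curve,
or a modular curve of $\cD$-elliptic sheaves. Nothing is assumed about
the ramification. For these $q$ this answers a question of Elkies.
\end{abstract}

\maketitle

\section{Introduction}

A curve of large genus $g$ over $\F_{q^2}$ has at most $(q-1+o(1))g$
rational points \cite{DV}. A sequence of curves attaining this bound is
called \textit{optimal}. The first examples were reductions of classical
modular curves and Shimura curves \cite{I1}, \cite{TVZ}. Drinfeld modular
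curves give others. Papikian \cite{Pa} deduced from his genus formula that
modular curves of $\cD$-elliptic sheaves of growing discriminant are
optimal, and he pointed out that all known examples are modular in some
sense. One would like to know whether this is forced.

The standard explicit examples, starting with \cite{GS}, have the
following form. Let $X_0$ be a smooth projective curve over $\F_{q^2}$,
and let $Z\subset X_0\times X_0$ be a curve with finite separable
projections. Let $X_n$ be the normalization of
$$
\{(x_0,\dots,x_n)\ :\ (x_{i-1},x_i)\in Z \text{ for } 1\leq i\leq n\}.
$$
We call $(X_n)$ a \textit{recursive tower} if all $X_n$ are geometrically
irreducible and $g(X_n)\to\infty$. In 1997 Elkies \cite{E1} asked whether
every optimal recursive tower is modular. This has been checked for
individual towers, cf. \cite{E1}, \cite{E2} and the survey \cite{Be}. We
prove the following.

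\begin{thm}\label{main}
Let $q\geq5$ be odd and let $(X_n)$ be an optimal recursive tower over
$\F_{q^2}$. For some $N\geq1$, the correspondence
$X_0\leftarrow X_N\to X_0$ given by $x_0$ and $x_N$ is separably dominated
by a finite \'etale correspondence $Y\leftarrow V\to Y$ of smooth connected
curves over $\overline{\F}_q$, every $X_n$ is dominated by a finite \'etale
cover of $Y$, and one of the following holds.
\begin{enumerate}
\item $Y\leftarrow V\to Y$ is the reduction of a correspondence on
$\Gamma\backslash\fh$ defined by an element of the commensurator of an
arithmetic Fuchsian group $\Gamma$. The covers dominating the $X_n$ are
reductions of the curves attached to subgroups of finite index.
\item There are a global function field $F$, places $o\neq\infty$ with
$\#\F_o=q$, a quaternion algebra $D$ over $F$ split at $o$ and $\infty$, and
a finite \'etale map from $Y$ to the geometric fibre at $o$ of a modular
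curve $X^\cD_I$ of $\cD$-elliptic sheaves. The two $\cD$-elliptic sheaves
so obtained on $V$ are isogenous.
\end{enumerate}
\end{thm}

Classical modular curves fall under (1), and Drinfeld modular curves under
(2) with $D$ the matrix algebra. As in \cite{Mo}, modularity is understood
up to commensurability: we do not claim that the covers involved are
congruence covers. The proof does not apply to even $q$ or to $q=3$.

In characteristic zero, Mochizuki \cite{Mo} deduced from a theorem of
Margulis that \'etale correspondences without a core are arithmetic.
Krishnamoorthy \cite{Kr1} asked for an analogue in characteristic $p$.
Building on work of Xia \cite{Xia}, he proved one for projective curves that
are assumed to carry an invariant versal Barsotti--Tate group \cite{Kr2}.
Here such a structure has to be produced from the number of points. We
use Ihara's problem of lifting a curve together with the graph of Frobenius
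and its transpose \cite{I2}, \cite{I3}. That problem is heavily
overdetermined. Our main point is that the recursion reduces the
obstructions to a single parameter, which is absorbed by the choice of the
base ring.

The paper is arranged as follows. Section \ref{s2} fixes notation. In
Section \ref{s3} we pass to a Galois closure and construct an invariant
differential. Section \ref{s4} computes the cohomology classes invariant
under the recursion, and Section \ref{s5} solves the lifting problem over a
discrete valuation ring $\fo$. If $\fo$ has characteristic zero we obtain
case (1), in Section \ref{s6}. Otherwise we construct a local shtuka in
Section \ref{s7} and a $\cD$-elliptic sheaf in Section \ref{s8}.

\section{Notation}\label{s2}

Throughout, $q=p^r\geq5$ is odd, $k_0=\F_{q^2}$, and $k$ is an algebraic
closure of $k_0$. A bar on a scalar denotes conjugation of $k_0/\F_q$, and
$\sigma$ is the $q$-th power map. Put
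$$
\alpha=2/(q-1).
$$
No number $p^j\alpha$ is an integer. For \v{C}ech cochains we write
$(\delta y)_{ij}=y_i-y_j$ and $(\delta a)_{ijk}=a_{ij}+a_{jk}-a_{ik}$.

If $\cM$ is a line bundle, $\cM^{[p^j]}\subset\cM^{p^j}$ is the subsheaf
of $p^j$-th powers. The canonical connection $d$ on $\cM^p$ has kernel
$\cM^{[p]}$, and its image is the kernel of the Cartier operator
$C:\Omega\otimes\cM^p\to\Omega\otimes\cM$.

We use the following results.
\begin{itemize}
\item[(A)] \cite{DV}, \cite{Ts}. For curves over $k_0$ with $g\to\infty$
having $(\beta_m+o(1))g$ closed points of degree $m$, one has
$\sum m\beta_m/(q^m-1)\leq1$.
\item[(B)] \cite{LS}. A vector bundle on a projective curve over $k$, all of
whose Frobenius pullbacks are semistable, becomes projectively trivial on a
finite cover.
\item[(C)] \cite{Ax}. If a disc in the algebraic closure of a local field of
characteristic $p$ is Galois stable, then every concentric disc of larger
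radius meets the perfect closure.
\item[(D)] (Wintenberger; see \cite[Thm. 1.1]{Ke}.) Every closed subgroup
$\Z_p^d$ of $\Aut_{\F_q}\F_q((t))$ is the Galois group of a totally ramified
extension of a local field, acting on its field of norms.
\item[(E)] \cite[Ch. IX]{Ma}. A lattice in $\mathrm{PSL}_2(\mathbb R)$ of
infinite index in its commensurator is arithmetic.
\end{itemize}
We also use the basic theory of slopes in equal characteristic
(classification, semicontinuity and slope filtration, cf. \cite{Ka2},
\cite{Ha}), and the theory of $\cD$-elliptic sheaves from \cite{LRS}.

\section{The Galois closure}\label{s3}

Let $E_{[a,b]}$ be the function field of the curve of sequences
$(x_a,\dots,x_b)$, put $E_0=E_{[0,0]}$, and let $\bL$ be an algebraic closure
of the union of these fields. Write $X_E$ for the curve with function field
$E$. An infinite separable extension of $E_0$ is \textit{optimal} if
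$\#X_E(k_0)/g(X_E)\to q-1$ along its finite subextensions.

\begin{lem}
There is an optimal Galois extension $L/E_0$ which contains all $E_{[a,b]}$
and has no proper optimal extension. The map $x_i\mapsto x_{i+1}$ extends to
an automorphism of $L$.
\end{lem}
\begin{proof}
As $E$ grows, $\#X_E(k_0)/[E:E_0]$ decreases and $(g(X_E)-1)/[E:E_0]$
increases. By (A), an infinite subextension $L'$ of an optimal field $L''$ is
therefore optimal, and the two limits are the same for $L'$ as for $L''$.
Equality of the limits means the following. For each finite
$E'\subset L''$, as $E$ runs through $L'$, the different of $E'E/E$ has degree
$o([E:E_0])$, and all but $o([E:E_0])$ rational places of $E$ split
completely in $E'E$. These conditions pass to composita. Hence every optimal
field lies in a unique maximal one.

Let $L$ be the maximal optimal field containing the optimal field
$E_{(-\infty,0]}$. By irreducibility,
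$E_{(-\infty,n]}=E_{(-\infty,0]}\otimes_{E_0}E_{[0,n]}$. So the compositum of
$E_{(-\infty,0]}$ with any $E_0$-conjugate of $E_{[0,n]}$ is isomorphic to
$E_{(-\infty,n]}$, and is optimal. Thus $L$ contains the normal closure of
$E_{[0,\infty)}/E_0$. Being the maximal optimal field containing that closure,
$L$ is Galois over $E_0$. It is also the maximal optimal field containing
$E_{(-\infty,1]}$, which gives the last claim.
\end{proof}

A \textit{shift} is an element of the double coset of this automorphism
under $\Gal(L/E_0)$. By irreducibility, the translates of $E_0$ under any
shift generate a copy of the tower. Let $G$ be the group generated by the
shifts. The limit of $(g(X_E)-1)/[E:E_0]$ is finite and positive, so $G$
preserves degrees of divisors when these are divided by $[E:E_0]$.

Call a place of $L$ a \textit{cusp} if its valuation is not discrete. Let $S$
be the set of the other places with residue field $k_0$. Both sets are
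$G$-stable. For a place $P$ of $E$ let $w(P)$ be the limit of the ratio of the
different exponent to the ramification index in $L/E$. If $P$ ramifies then
$w(P)\geq1/2$, so only finitely many places ramify. Hence for all large $E$
the extension $L/E$ is unramified outside the cusps. We call such a field $E$
a \textit{level}. Let $U_E\subset X_E$ be the complement of the cusps, and
$U=\varprojlim U_E$. The set $S$ lies over the points of $U_E(k_0)$ that split
completely.

A \textit{divisor} is a real divisor on some finite extension of $E_0$ in
$\bL$, identified with its pullbacks. Put $R_E=\sum w(P)P$; its nonzero
coefficients are at least $1$. Then $\Omega=\Omega_{X_E}(R_E)$ is independent
of the level, and optimality says that $\deg\Omega=\alpha\deg S$. Put
$T=\Omega^{-1}$.

A group of automorphisms of $\bL$ lying over $G$ is \textit{big} if it
contains an open subgroup of $\Aut(\bL/E_0)$ and a positive power of a
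$k$-linear extension $\gamma$ of a shift. Part (2) of the next lemma is a form
of the uniqueness of the split locus, cf. \cite{HP}, \cite{Kr1}.

\begin{lem}\label{big}
Let $H$ be big and $\gamma$ as above.
\begin{enumerate}
\item An element of $\bL$ fixed by a power of $\gamma$ is constant.
\item A divisor fixed by a power of $\gamma$ is a multiple of $S$. In
particular, an $H$-invariant function on the places above $S$ is constant.
\item Every place of $\bL$ above a cusp is fixed by an element of $H$ which
multiplies its valuation by a number different from $1$.
\item If $L'/L$ is finite separable and $L'k$ is $H$-stable, then the
different of $L'/L$ vanishes at the cusps. If moreover $L'/L$ is unramified
elsewhere and split over $S$, then $L'=L$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) If $\gamma^N$ fixes a nonconstant $f$, then a power of $\gamma$ fixes the
finite extension $E_0k(f)$ of $k(f)$, and the tower is finite.

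(2) The fixed divisors are spanned by rational ones. Subtracting a multiple
of $S$, we may assume that the degree is zero. Then a multiple of the divisor
is $\mathrm{div}(f)$, and $\gamma^Nf/f$ is a root of unity. Apply (1).

(3) Otherwise, transporting the valuation along the $H$-orbit of the place
gives a nonzero invariant divisor supported at the cusps.

(4) The different of $L'/L$ is the decreasing limit of the differents at
finite levels. It is an invariant divisor, so (2) applies. Under the further
hypotheses $L'$ is optimal.
\end{proof}

From now on \textit{invariant} means fixed by an open subgroup of finite index
in $G$. By Lemma \ref{big}(2), a nonzero invariant rational section of
$\Omega^m$ has divisor $m\alpha S$. Therefore
\begin{equation}\label{wt}
\Omega^m\text{ has no nonzero invariant section over $L$ unless }m\alpha\in\Z.
\end{equation}

\begin{thm}\label{omega}
There is an invariant section $\omega$ of $\Omega^{1-q}$ over $L$ with divisor
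$-2S$. For any uniformizer $u$ at a point of $S$ one has
$\omega=(au^{-2}+\cdots)du^{1-q}$ with $a\in\F_q^\times$.
\end{thm}
\begin{proof}
The divisor $\gamma R_E-R_E$ is rational, and it determines $R_E$ by Lemma
\ref{big}(2). So $R_E$ is rational. Hence for some $m\geq1$ there is a section
$\omega_m$ of $\Omega^{m(1-q)}$ with divisor $-2mS$, and it is invariant. Take
$m$ minimal. If $p\mid m$, then $d\omega_m/\omega_m$ is a nonzero invariant
differential, contrary to (\ref{wt}). So an $m$-th root $\omega$ of $\omega_m$
is unramified outside the cusps.

A change of $u$ multiplies the coefficient $a$ by a norm from $k_0$ to $\F_q$.
By Lemma \ref{big}(2), the class of $a$ in $k^\times/\F_q^\times$ is the same
at all places above $S$. Rescale $\omega$ to make it trivial. Then the
expansions of $\omega$ have coefficients in $k_0$, so $\omega$ is defined over
$L$ by Lemma \ref{big}(4).
\end{proof}

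Fix a differential $\varpi$ over a tame extension of $L$ with
$\varpi^{1-q}=\omega$. We often identify a section $f\varpi^m$ of $\Omega^m$
with the function $f$. The order of this section along $S$ is
$\ord(f)+m\alpha$, and at any other place it is $\ord(f)$.

\section{Invariant cohomology}\label{s4}

The \textit{height} of $f\in\bL$ is the normalized degree of its polar
divisor. Let $u\in E$ be separating. Since the different of $L/E$ is bounded,
$d/du$ preserves sets of bounded height in $L$, and it lowers orders at a cusp
by a bounded amount. The terms of the expansion $f=\sum_{i<p}f_i^pu^i$ are
obtained from $f$ by polynomials in $u\,d/du$, so the same holds for them.

Now let $u$ be a uniformizer at a cusp, and write
$L^{\perf}=\bigoplus Lu^i$ with $i\in\Z[1/p]\cap[0,1)$. For $j\geq1$ let
$y^{(j)}$ be the part of $y$ in which $i$ has denominator exactly $p^j$.
Projection from $L^{1/p^j}$ to $L^{1/p^{j-1}}$ lowers orders by $O(p^{-j})$.
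Summing these losses gives
\begin{equation}\label{est}
\ord(y^{(j)})\geq\ord(y)-c_0p^{-j}.
\end{equation}
The constant $c_0$ depends only on the bound for the different, so the same
estimate applies to the extensions in Lemma \ref{big}(4).

Cover some $U_E$ by finitely many affine charts with \'etale coordinates. We
require each chart to contain at most one point under $S$, at which its
coordinate vanishes. Their $G$-translates form a cover $(U_i,u_i)$ of $U$.

\begin{defn}
A \textit{cochain} is an invariant \v{C}ech cochain for such a cover whose
values have bounded height. For a quotient sheaf we ask for representatives of
bounded height. We denote by $H^n$ the cohomology of these cochains, in the
limit over levels and covers.
\end{defn}

A cocycle $a$ of rational sections of $\Omega^m$ defines an affine line $P$
over $\bL$, whose points are the families $y$ with $\delta y=a$. The bound on
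heights replaces a regularity condition at the cusps, as follows.

\begin{lem}\label{disc}
At the places above the cusps there is an invariant family of closed discs of
radius one in $P(\bL)$.
\end{lem}
\begin{proof}
Consider triples $(c,\epsilon,B)$, where $c$ is a cusp, $\epsilon>0$, and
$B\subset P(L)$ is a disc $\ord_c(y-y_0)\geq-\epsilon$. Give the cusps the
measure which computes degrees of divisors, give $\epsilon$ Lebesgue measure,
and count the discs. The resulting measure is invariant. Let $1_y$ be the
indicator function of the triples with $y\in B$. Then $\|1_y-1_{y'}\|_2^2$ is
at most twice the height of $y-y'$.

The origins of the charts thus give a bounded invariant subset of an affine
Hilbert space. Its circumcentre $\psi$ is invariant and is a limit of convex
combinations of functions $1_y$. So $\psi$ increases with $B$, and
$\sum_B\psi(c,\epsilon,B)\leq1$. For almost every $c$, the discs with
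$\psi>1/2$ therefore form a chain, defined for $\epsilon>\epsilon(c)$. Here
$\epsilon(c)<\infty$ because $\psi-1_y\in L^2$. The Galois orbits of cusps have
positive measure, so we obtain an invariant chain at every cusp. Lemma
\ref{big}(2) gives $\epsilon(c)=0$.

It remains to find an algebraic point in the chain. Fix an origin and a place
above $c$, and enlarge $E$ so that the origin and $\varpi$ are defined over it.
By (C), every disc of the chain meets $E_c^{\perf}$. The polar parts of these
points converge to a formal sum $y$ of monomials $u^{-m/p^j}$, $p\nmid m$.
Every disc also contains a point over $L$, so (\ref{est}) shows that $m$ is
bounded.

Let $\phi$ be the $p$-th power map, and let $M_E$ be the module of polar parts
in $E_c^{\perf}$. It is free over $\F_p[\phi^{\pm1}]$, and we have shown that
$y\in M_E\otimes\F_p((\phi^{-1}))$. Take $g$ as in Lemma \ref{big}(3).
Invariance of the chain says that $(g-1)y\in M_{E'}$ for some finite $E'/E$.
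The linear map $g-1:M_E\to M_{E'}$ is injective, since $g$ changes pole
orders. By linear algebra, $y\in M_E\otimes\F_p(\phi)$. So $y$ satisfies an
additive polynomial equation modulo integral elements, and a root of this
equation lies in every disc of the chain. The intersection of the chain is the
required disc.
\end{proof}

Consequently a cocycle with values in $\cM=\Omega^{-a}(mS)$ defines an
invariant extension $0\to\cM\to\cV\to\cO\to0$ on a complete curve with function
field in $\bL$. By taking $p$-th powers, we may allow cocycles over
$L^{1/p^j}$ and $m\in\Z[1/p]$.

\begin{thm}\label{inst}
Suppose $m<a\alpha$. Then every cocycle with values in $\cM$ equals $\delta y$
for an invariant family $y$ of rational sections over $L^{\perf}$. As a section
of $\cM$, each $y_i$ is regular on $U_i-S$ and has a pole of order less than
$(a\alpha-m)/2$ along $S$.
\end{thm}
\begin{proof}
Suppose all Frobenius pullbacks of $\cV$ are semistable. By (B), $\mathbb
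P(\cV)$ is trivial over $\bL$, and a power of $\gamma$ acts on it through
$\PGL_2(k)$, which is a torsion group. The subbundle $\cM$ is then a point of
$\mathbb P^1(\bL)$ fixed by a power of $\gamma$, so it is constant. This
contradicts $\deg\cM<0$.

So over $\bL$ there is a unique line subbundle of degree greater than
$\frac12\deg\cM$. It is invariant and different from $\cM$. Its image in $\cO$
is $\cO(-m'S)$ by Lemma \ref{big}(2), with $m'<(a\alpha-m)/2$. This subbundle
gives $y$.
\end{proof}

\begin{cor}\label{van}
\begin{enumerate}
\item Let $1\leq i<r$. If $y$ is an invariant family of rational sections of
$\Omega^{1-p^i}$ over $L^{\perf}$ and $\delta y$ is defined over $L$, then so is
$y$. Moreover $H^1(\Omega^{1-p^i})=0$.
\item $H^1(\cO)=0$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) Suppose $j\geq1$ is minimal such that $y^{p^j}$ is defined over $L$. Then
$d(y^{p^j})$ is a nonzero invariant section of $\Omega^{m}$ with
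$m=1+p^j-p^{i+j}$. Reducing the exponents modulo $r$ replaces $m$ by an odd
number of absolute value at most $q/p<(q-1)/2$. This contradicts (\ref{wt}).
The vanishing follows from Theorem \ref{inst}, since the pole order it allows
is less than $1$.

(2) The extension $\cV$ splits on a finite cover. So the cocycle is $\delta y$
with $y$ regular over $\bL$ and unique up to a constant. The argument of (1),
now with $m=1$, shows that $y$ is separable over $L$. Automorphisms move $y$ by
constants. Hence $Lk(y)$ is stable under a big group and is unramified outside
the cusps. By Lemma \ref{big}(2), the class of $y_i(s)$ in $k/k_0$ is the same
at all places $s$ above $S$. Subtract a constant to make it zero. Then $S$
splits in $L(y)$, so $y$ is defined over $L$ by Lemma \ref{big}(4). Its orbit
lies in $y+k_0$, so it is invariant.
\end{proof}

Put $\cQ(m)=T^q(mS)/T^{[q]}$. A section $(\varrho/u+\cdots)\,du^{-q}$ of
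$T^q(S)$ has a \textit{residue} $\varrho$ at a point of $S$, well defined up to
$\F_q^\times$. Let $\cN\subset\cQ(1)$ be the subsheaf with residues in $\F_q$.
The sequence
$$
0\to T^p/T^{[p]}\xrightarrow{\ d\ }\Omega^{1-p}\xrightarrow{\ C\ }\cO\to0
$$
sends $1$ to a cocycle $c$. Raising to the power $q/p$ embeds $T^p/T^{[p]}$ in
$\cN$, and we regard $c$ as a cocycle of $\cN$. Let $\cB$ be the image of this
embedding if $r\geq2$, and let $\cB=\cQ(1)$ if $r=1$.

\begin{lem}\label{dich}
One has $H^1(\cQ(1)/\cB)=0$, and every class in $H^1(\cN)$ or $H^1(\cQ(1))$ is
$\lambda c$ with $\lambda\in k_0$. The pairs $(y,\lambda)$, where $y$ is a
$0$-cochain of $\cQ(1)$ with $\delta y=\lambda c$, form a line over $k_0$. It
is spanned by a pair $(x,\lambda_0)$ in which all residues of $x$ lie in
$\F_q^\times$. Thus there are two cases:
\begin{itemize}
\item[(I)] $\lambda_0\neq0$, and $H^0(\cQ(1))=H^1(\cQ(1))=0$;
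\item[(II)] $\lambda_0=0$, $H^0(\cN)=\F_qx$ with $dx=\omega$, and
$H^1(\cN)\cong k_0$.
\end{itemize}
\end{lem}
\begin{proof}
Let $w$ be a cocycle of $\cQ(1)$. Then $dw$ has values in
$\Omega^{1-q}(2S)=\cO\omega$. So $dw=\delta b$, with $b$ unique up to
$k_0\omega$. If $w$ lies in $\cN$, the leading coefficients of $b$ modulo $\F_q$
form an invariant function on $S$, and we choose $b$ to make it zero.

The sections $Cb_i$ glue to an invariant section of $\Omega^{1-q/p}$. If
$r\geq2$, it vanishes by (\ref{wt}). Then $b=dy$, and $w-\delta y$ is the $p$-th
power of a cocycle of $T^{q/p}/T^{[q/p]}$. Repeat this using Corollary
\ref{van}(1); from now on $b$ is unique. At the last step $Cb$ is a constant,
and the remaining cocycle is cohomologous to a multiple of $c$.

Applied to $w=0$ and $b=\omega$, the procedure produces $(x,\lambda_0)$. Since
the first $b$ was the only choice, every pair $(y,\lambda)$ is a multiple of
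this one.
\end{proof}

Put $\theta_i=d\log(\omega/du_i^{1-q})$ and $\beta_{ij}=d\log(du_j/du_i)$. The
form $\theta_i$ has simple poles along $S$ with residue $-2$, and
$\delta\theta=\beta$. The next lemma will show that the obstructions which
actually occur are defined over $\F_q$.

\begin{lem}\label{nores}
Let $x$ be a $0$-cochain of $T^q(S)$ with nonzero residues, such that
$\delta x=h^{q/p}$ for a cochain $h$ of $T^p$. There is no cocycle $A$ of
$\Omega^{1-p}(S)$, nor of $\Omega^{1-p}(2S)$ if $r=1$, whose residue as a
$T^p$-valued differential is a nonzero constant multiple of $h|_S$.
\end{lem}
\begin{proof}
Let $r\geq2$, scale $A$ to have residue $-2h$, and put $\chi_i=x_i^{p/q}$. Then
$\delta(\chi\theta)_{ij}=h_{ij}\theta_i+\chi_j\beta_{ij}$. So
$A-\delta(\chi\theta)$ has values in $\Omega^{1-p}(\frac pqS)$, and
$p/q<(p-1)\alpha$. By Theorem \ref{inst}, $A=\delta y$, where
$y_i-\chi_i\theta_i$ has a pole of order less than $1+p/q$. Hence $y_i$ has a
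pole of order exactly $1+p/q\notin\Z$, contrary to Corollary \ref{van}(1).

Let $r=1$. Then $A$ is a coboundary by Corollary \ref{van}(2), hence so is
$h|_S$. After changing $x$ by regular sections, $h$ is a cocycle of $T^p(-S)$.
By (\ref{wt}), $x$ is the only invariant family with $\delta x=h$. As a section
of $T^p(-S)$ it has a pole of order $2>(p\alpha+1)/2$, contrary to Theorem
\ref{inst}.
\end{proof}

\section{Lifting the Frobenius correspondence}\label{s5}

Let $W$ be the ring of Witt vectors of $\F_q$, and let $\Lambda$ be a finite
local $W$-algebra with residue field $\F_q$. A \textit{lifting} is a smooth
lifting of $U$ over $\Lambda$, with a $\Lambda$-linear lifting $\Phi$ of $\sigma$
on $U-S$, both defined at some level. A power series $\Psi(u,v)$ over
$\Lambda\otimes_WW(k_0)$ is \textit{Hermitian} if $\bar\Psi(v,u)=\Psi(u,v)$.

\begin{defn}
A lifting is \textit{admissible} if at each point of $S$, in a local coordinate
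$u$, one has $\Psi(u,\Phi u)=0$ for a Hermitian $\Psi$ lifting
$$
\Psi_0=(v-u^q)(u-v^q).
$$
\end{defn}

This is Ihara's condition \cite{I2}. It does not depend on $u$. An admissible
lifting extends locally along any surjection $\Lambda'\to\Lambda$ with kernel
$J$ of square zero. Two extensions differ by a $\Phi$-derivation $a$, and at a
point of $S$
\begin{equation}\label{loc}
a(u)=-B(u,\Phi u)/\Psi_v(u,\Phi u),
\end{equation}
where $B$ is Hermitian with coefficients in $J$. A vector field $\xi$ with
coefficients in $J$ changes $\Phi$ by $[\Phi,\xi]=\Phi\xi-\xi\Phi$.

Suppose $J\cong\F_q$. Then $[\Phi,\xi]=\xi^q$, and the denominator in
(\ref{loc}) is $u-u^{q^2}$. The numerator runs over all series with constant
term in $\F_q$, and vanishes only if $\Psi_0$ divides $B$. By induction on the
length of $\Lambda$, liftings have no automorphisms and $\Psi$ is unique up to a
Hermitian unit. The admissible extensions form a torsor under $\cN$. For an
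invariant lifting the obstruction therefore lies in $H^1(\cN)$, once we know
that heights are bounded.

To see this, fix two charts and move the second by $g\in G$. The families
$(f_g)$ of bounded height form a ring. By the beginning of Section \ref{s4},
each of the two coordinates is a $p$-basis of this ring. Gluing maps and
obstruction cochains are constructed by lifting along nilpotent ideals,
expanding in a $p$-basis and extracting $p$-th roots. All of this can be done
over that ring, so every cochain below has bounded height.

\begin{thm}\label{lift}
There are a complete discrete valuation ring $\fo$, with residue field $\F_q$
and uniformizer $t$, and compatible invariant admissible liftings over the rings
$\fo/t^n$, such that $d\Phi/t\equiv\omega \bmod t$. The action of $G$ extends to
them, semilinearly with respect to a continuous homomorphism
$\rho:G\to\Aut_W(\fo)$.
\end{thm}
\begin{proof}
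\textit{Case} (I). We take $\fo=W$. Suppose an invariant admissible lifting
modulo $p^{n+1}$ is given, with $n\geq0$. By Lemma \ref{dich} it has a unique
invariant extension modulo $p^{n+2}$ whose equations along $S$ have the form
\begin{equation}\label{nu}
\Psi_i+p^{n+1}\nu_i,\qquad \Psi_i\text{ Hermitian},\quad\nu_i\text{ constant}.
\end{equation}
We must show that $\nu_i\equiv\bar\nu_i\bmod p$.

Work first modulo $p^2$. Lift the coordinates $u_i$, and let $\varphi_i$ be the
lifting of the $p$-th power map with $\varphi_i(u_i)=u_i^p$. With
$m_{ij}=du_j/du_i$, put
$$
x_i=\frac{\Phi-\varphi_i^r}p,\quad h_{ij}=\frac{\varphi_j-\varphi_i}p,\quad
\eta_i=\frac{d\varphi_i}p,\quad
\ell_{ij}=\frac1p\left(\frac{\varphi_i(m_{ij})}{m_{ij}^p}-1\right).
$$
These are sections of $T^q(S)$, $T^p$, $\Omega^{1-p}$ and $\cO$. They satisfy
$$
\delta x=h^{q/p},\quad dh_{ij}=\eta_j-\eta_i,\quad
d\ell_{ij}=\eta_i\beta_{ij}^p-\beta_{ij},\quad
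(\delta\ell)_{ijk}=h_{ij}\beta_{jk}^p .
$$
Since $C\eta_i=1$, the cocycle $h$ represents $-c$. So the residues $\varrho_i$
of $x_i$ are nonzero by Lemma \ref{dich}. Put
$Q_{ij}=\ell_{ij}^{q/p}x_i+\frac12\beta_{ij}^qx_i^2$. The relations above give
\begin{equation}\label{dQ}
(\delta Q)_{ijk}=\left(-\ell_{jk}h_{ij}+\tfrac12\beta_{jk}^ph_{ij}^2\right)^{q/p}.
\end{equation}

Now extend the lifting modulo $p^{n+3}$ on each chart, keeping the form
(\ref{nu}), and let $w_{ij}=(\Phi_j-\Phi_i)/p^{n+2}$. We compute the pole of
$w_{ij}$ at a point of $S$. Write $u=u_i$ and
$u_j\equiv a(u+bu^2+\cdots)\bmod p$. In the coordinate $u$, the series $\Psi_j$
agrees with $\Psi_i$ modulo $p^{n+1}$ up to a Hermitian unit $\epsilon$, and
$\epsilon\equiv a\bar a(1+bu+\bar bv+\cdots)\bmod p$. After division by
$\epsilon$, the two equations differ by $p^{n+1}B$, where
$$
B=B_1+\nu_j\epsilon^{-1}-\nu_i
$$
and $B_1$ is Hermitian. Both equations define the same $\Phi$ modulo $p^{n+2}$,
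so $v-u^q$ divides $B$ modulo $p$. Put $\nu=\nu_j/a\bar a$. Modulo $p$, the
constant term shows that $\nu-\bar\nu=\nu_i-\bar\nu_i$. The coefficient of $u$
in $B$ vanishes, so that of $v$ is $(\bar\nu-\nu)\bar b$. Since
$\Phi u-u^q\equiv p(\varrho_i/u+\cdots)$, we get
$$
w_{ij}=(\nu-\bar\nu)\varrho_i\bar b\,u^{-2}+O(u^{-1}),\qquad
Q_{ij}=\varrho_i^2\bar b\,u^{-2}+O(u^{-1}).
$$
The ratio $\mu=(\nu_i-\bar\nu_i)/\varrho_i$ does not depend on the chart. It is
an invariant function on $S$, hence constant.

Suppose $\mu\neq0$. By (\ref{dQ}), $\mu^{-1}w-Q$ is a cocycle of $\cQ(1)/\cB$.
After changing $w$ by a coboundary it equals $f^{q/p}$, where $f$ is a cochain of
$T^p$, or of $T^p(S)$ if $r=1$. Then
$\delta f\equiv\ell_{jk}h_{ij}-\frac12\beta_{jk}^ph_{ij}^2$ modulo $p$-th powers.
Differentiating,
$$
\delta(df)_{ijk}=-\beta_{jk}h_{ij}+\ell_{jk}\eta_j-(\ell_{jk}-\beta_{jk}^ph_{ij})\eta_i.
$$
The last two terms are the coboundary of $\ell_{ij}\eta_i$, and
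$\beta_{jk}h_{ij}$ is the coboundary of $h_{ij}\theta_j$. So
$df_{ij}-\ell_{ij}\eta_i+h_{ij}\theta_j$ is a cocycle with residue $-2h$. This
contradicts Lemma \ref{nores}. Hence $\mu=0$ and the induction continues. The
liftings are unique, so $G$ acts. Finally $d\Phi/p\in\F_q^\times\omega$ modulo
$p$, and we take for $t$ a suitable unit multiple of $p$.

\textit{Case} (II). The section $x$ defines a lifting over
$\Lambda_1=\F_q[t]/t^2$. Suppose we have one over
$\Lambda_n=W[t]/(t^{n+1},p-\vartheta)$, where $n\geq1$ and
$\vartheta\in t^2W[t]$. For $\mu\in\F_q$, identified with its Teichm\"uller
lift, put $\vartheta_\mu=\vartheta+\mu t^{n+1}$. The rings
$W[t]/(t^{n+2},p-\vartheta_\mu)$ are extensions of $\Lambda_n$ by $\F_q$. Their
Baer differences are multiples of the pullback of $W/p^2\to\F_q$, whose
obstruction class is $\pm c$, as the local liftings $\varphi_i^r$ show. So the
obstruction for $\vartheta_\mu$ is $(\lambda\pm\mu)c$, with $\lambda\in k_0$
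independent of $\mu$. It suffices to prove that $\lambda\in\F_q$.

Represent $x$ by functions $x_i$ with $dx_i=\varpi$, of order $1+\alpha$ along
$S$. Then $\delta x=b^q$ for a cochain $b$ of $T$. Let
$\Theta(y,y')=((y+y')^p-y^p-y'^p)/p$. The sections $x_i^{p-1}$ of
$\Omega^{1-p}$ are regular and are mapped to $1$ by $C$. So $c$ is represented by
$e^{q/p}$, where $e_{ij}=\Theta(x_j,b_{ij}^q)$. As a section of $T^p$, $e_{ij}$
vanishes on $S$. Moreover
$$
\delta(e^{q/p})=\xi^q,\qquad \xi_{ijk}=\Theta(b_{ij},b_{jk})^{q/p}.
$$

Consider now the rings $W[t]/(t^{n+3},p-\vartheta_\mu)$. They are extensions of
$\Lambda_n$ by ideals of square zero isomorphic to $\Lambda_1$. Using the
obstruction for $\mu=0$, and the difference of those for $\mu=0$ and $1$, we
obtain cochains $a$ and $a'$ of $\Phi$-derivations over $\Lambda_1$. They have
the form (\ref{loc}), reduce to $\lambda e^{q/p}$ and $e^{q/p}$, and satisfy
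$$
\delta a=[\Phi,\zeta],\qquad\delta a'=[\Phi,\zeta'],\qquad
\zeta\equiv\bar\lambda\xi,\quad\zeta'\equiv\xi\pmod t.
$$
Since $e$ vanishes on $S$, the series $B$ in (\ref{loc}) lie in $(u,v)^2$ modulo
$t$. As $\Phi u=u^q+t\,O(u^{-1})$, both $a(u)$ and $a'(u)$ are
$O(u)+t\,O(u^{-1})$. Hence $a-\lambda a'=tw$ for a cochain $w$ of $T^q(S)$. We
have
$$
\delta(a-\lambda a')=[\Phi,\zeta-\bar\lambda\zeta']+(\lambda-\bar\lambda)\zeta'\Phi
$$
and $\zeta'\Phi=t\omega\xi$. In terms of functions this says that
$\delta w\equiv(\lambda-\bar\lambda)\xi$ modulo $q$-th powers.

Suppose $\lambda\neq\bar\lambda$. Then $w/(\lambda-\bar\lambda)$ is a cocycle
modulo $\cB$, so up to a coboundary it is $f^{q/p}$ as in case (I). Now
$\delta f\equiv\Theta(b_{ij},b_{jk})$ modulo $p$-th powers. Therefore
$df+b^{p-1}db$ is a cocycle. The function $b$ is $u^\alpha$ times a regular
function, so this cocycle has residue $\alpha b^p$. This contradicts Lemma
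\ref{nores} with $h=b^p$.

So exactly one $\mu$ kills the obstruction, and we put
$\fo=\varprojlim\Lambda_n$. At each step the invariant extensions form a torsor
under $\F_qx$, on which the automorphisms $t\mapsto t+\mu't^{n+1}$ act simply
transitively. Thus the ring and the lifting together are unique up to a unique
isomorphism. This gives the action of $G$.
\end{proof}

The ring $\fo$ is either finite over $W$ or equal to $\F_q[[t]]$.

\begin{lem}\label{twist}
The homomorphism $\rho$ is trivial on $\Gal(L/E)$ for some level $E$, and on
$\gamma^N$ for some shift $\gamma$ and some $N\geq1$.
\end{lem}
\begin{proof}
We may assume $\fo=\F_q[[t]]$, since otherwise $\Aut_W(\fo)$ is finite. The
graph of a high power of Frobenius meets $Z$ in many points, with bounded
multiplicities. So there is a closed point $P$ of $X_0$, unramified in $L$ and
not under $S$, such that some closed point of $Z$ has both images equal to $P$.
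Hence some shift $\gamma$ fixes a place above $P$. Extend this place and $\gamma$
to $Lk$, and let $\varphi\in\Gal(Lk/E_0)$ be the Frobenius element. Changing
$\gamma$ by the decomposition group, we may assume that it acts on $k$ as
$\sigma^j$ with $j\in\Z$. The decomposition group acts faithfully on $k$, so
$\gamma$ commutes with a power of $\varphi$. Replace $\varphi$ by this power; it
acts on $k$ as $\sigma^n$.

The completed local ring of the lifting is $k[[t,u]]$. It has a unique
$\Phi$-stable section, which we take to be $u=0$. The maps
$A=\Phi^n\varphi^{-1}$ and $B=\gamma^n\varphi^{-j}$ are $k$-linear and commute.
On $(u)/(u^2)\cong k[[t]]$ they act as $\pi g$ and $eg'$, where
$g=\rho(\varphi)^{-1}$, $g'=\rho(\gamma^n\varphi^{-j})$, $\ord(\pi)>0$ and $e$ is
a unit. Thus
\begin{equation}\label{comm}
gg'=g'g,\qquad g'(\pi)/\pi=g(e)/e.
\end{equation}
The operator $eg'$ has infinite order. Indeed, a $k[[t]]$-linear automorphism
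$u\mapsto u+cu^m+\cdots$ with $m\geq2$ can commute with $\Phi$ only if $c=0$,
since the linear coefficient of $\Phi u$ has order one. And no power of $B$ is
trivial, by Lemma \ref{big}(1).

Suppose $g$ has infinite order. After replacing $A$ and $B$ by powers, either
$g,g'$ are a basis of a group $\Z_p^2$, or $g$ generates $\Z_p$ and $g'=g^b$ with
$b\in\Z_p$. Let $M_\infty/M_0$ be the extension given by (D), with residue field
extended to $k$. Then $\pi$ and $e$ are norm-compatible systems $(\pi_M)$ and
$(e_M)$. They satisfy (\ref{comm}), and $\ord_M(\pi_M)=\ord(\pi)$.

In the first case let $M$ be the fixed field of $g$ and $g'^{p^m}$. Then
$\pi_M\in M_0$, so $p^m$ divides $\ord(\pi)$ for all $m$, which is absurd. In
the second case let $[M:M_0]=p^m$, and choose a positive integer
$b_m\equiv b\bmod p^m$. Then $e_M/\prod_{i<b_m}g^i(\pi_M)\in M_0$, so $p^m$
divides $b_m\ord(\pi)$. Hence $b=0$ and $g(e)=e$. Then $e\in k^\times$ and $eg'$
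has finite order, again a contradiction.

So $g$ has finite order. Replacing $A$ by a power, we get $g'(\pi)=\pi$. Hence
$g'$ and $\rho(\gamma)$ have finite order too. Finally, $P$ has finite
decomposition group in the extension of $E_0$ cut out by $\rho$. If that
extension were infinite, the places above $P$ would contribute positively to the
sum in (A), which is already exhausted by $S$.
\end{proof}

Fix such $E$, $\gamma$ and $N$, and let $H$ be the big group lying over the
subgroup they generate. The lifting descends to $U_E$. Let $\cK$ be the
resulting complete lifting of the separable closure of $L$. Since $d\Phi/t$ is a
unit, there is a basis $\tilde\varpi$ of the differentials of $\cK$ with
$\Phi^*\tilde\varpi=t\tilde\varpi$, unique up to $\fo^\times$. We may assume
that it lifts $\varpi$. The group $H$ acts on it by a character
$\chi:H\to\fo^\times$.

\begin{lem}\label{chi}
The character $\chi$ has finite image on the inertia group at each cusp.
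\end{lem}
\begin{proof}
Lemma \ref{big}(4) applies to the extension of $L$ cut out by $\chi\bmod t^n$.
So the abelian extension of $E$ cut out by $\chi$ has bounded different at the
cusps. By local class field theory its inertia groups there are finite.
\end{proof}

\section{Shimura curves}\label{s6}

In this section $\fo$ has characteristic zero.

\begin{lem}
For large $E$, the extension $L/E$ is tame.
\end{lem}
\begin{proof}
Let $\mathcal G$ be the Lubin--Tate group of $f(y)=ty+y^q$, with logarithm
$\ell$, and let $\partial$ be the derivation dual to $\tilde\varpi$. Put
$\mathbb D=\exp(\ell(y)\partial)=\sum\partial_ny^n$. From
$\partial\Phi=t\Phi\partial$ we get $\mathbb D(\Phi a)=(\Phi\mathbb Da)(f(y))$.

We claim that each $\partial_n$ preserves $\cK$. Suppose this holds below
$n\geq2$. By formal smoothness, $\mathbb D-c\,\partial\,y^n$ is an integral
homomorphism modulo $y^{n+1}$ for some $c\in\cK[1/p]$. Any integral homomorphism
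satisfies the preceding identity modulo $t$. Subtracting the two identities shows
that $c-t^{n-1}\Phi(c)$ is integral, hence so is $c$. This proves the claim.
Reducing modulo $t$, we get an action of $\mathcal G\otimes k$ on the separable
closure of $L$.

The operator $\partial_n$ is defined over a finite extension $L'$ of $L$ cut out
by $\chi$, and it commutes with a big group. At a cusp,
$\ord(\partial_na)-\ord(a)$ is bounded below on $L'$, because the different is
bounded. By Lemma \ref{big}(3) it is therefore nonnegative.

Choose a finite extension $E'/E$ over which $\chi$ is unramified at the cusp,
with uniformizer $u$. Then $\mathcal G\otimes k$ acts nontrivially on $k[[u]]$,
preserving the ideal $(u)$. The group scheme of automorphisms of $k[u]/u^m$
preserving $(u)$ is an extension of $\mathbb G_m$ by a group of finite $p$-power
exponent. Since $\mathcal G$ is $p$-divisible, it must map nontrivially to
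$\mathbb G_m$, so it has height one. Then $\varpi$ is a multiple of a logarithmic
differential, and has at most a simple pole on $X_{E'}$. By Lemma \ref{big}(4),
this pole order is the number $w$ for $LE'/E'$. An infinitely ramified Galois
extension with $w\leq1$ is tame. So the wild inertia groups of $L/E$ are finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} when $\fo$ has characteristic zero]
Take $L/E$ tame. We show that the lifting extends smoothly over each cusp, with a
parameter $u$ such that $\Phi u/u^q$ is a unit. Such an extension, with its ideal
$(u)$, is unique, since $\xi^q$ is logarithmic only if $\xi$ is. It is
compatible with tame covers. Suppose it exists modulo $t^n$. The obstruction
modulo $t^{n+1}$ is a polar part in $T^q$ modulo $q$-th powers. The least pole
order of a representative is unchanged by tame base change. It therefore defines
an invariant divisor supported at the cusps, which is zero.

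By Grothendieck's existence theorem, all $X_{E'}$ with $E\subset E'\subset L$ lift
to curves with marked cusps, compatibly with the inclusions and with $\gamma^N$.
Take $Y=U_E\otimes k$ and $V=U_{E'}\otimes k$, where $E'$ contains $E$,
$\gamma^NE$ and $E_{[0,N]}$. Over $\mathbb C$ we get a hyperbolic curve
$\Gamma\backslash\fh$ with an \'etale correspondence, given by an element of the
commensurator. Its iterates have components lifting
$E\cdot\gamma^NE\cdots\gamma^{nN}E$, whose degrees are unbounded. So $\Gamma$ has
infinite index in its commensurator, and it is arithmetic by (E).
\end{proof}

\section{The local shtuka}\label{s7}

From now on $\fo=\F_q[[t]]$. Write $[t]y=ty+y^q$ for the Carlitz module. We use a
second copy $\F_q[[z]]$ of $\fo$ for coefficients, and put $K=\F_q((z))$. A
\textit{local shtuka} over a ring $A$ is a locally free $A[[z]]$-module of rank
two, with a $\sigma$-linear map $\tau$ whose determinant is $z$ times a unit. The
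next lemma constructs a Serre--Tate coordinate, cf. \cite{Ka3}.

\begin{lem}\label{ST}
Let $A$ be a strict local ring of $U-S$ and $\tilde A$ its lifting. For each
$n\geq1$ there is $x_n\in\tilde A$ such that $dx_n$ is a basis and
$\Phi x_n\equiv[t]x_n\bmod t^{n+1}$. The solutions of this congruence are exactly
the elements of $[\F_q[t]]x_n+[t^n]\tilde A$.
\end{lem}
\begin{proof}
The map $\Delta=\Phi-[t]$ is additive, commutes with $[t]$, and has image in
$t\tilde A$. Write $\Phi u\equiv u^q+ta$, and let a prime denote $d/du$. Modulo
$t$ we have $\Delta(y)/t=a(y')^q-y+b^q$, where $b$ can be prescribed by choosing
the lift of $y$. Since $a'$ is a unit, we can take $x_1=ac^q$ with $c^{1-q}=a'$.

Now use $u=a=x_1$. The map $\Delta/t$ is surjective modulo $t$: it sends
$y=e+uc^q$ to $-e$ when $c-c^q=e'$. Hence we can take $x_{n+1}=x_n+[t^n]y$.

If $\Delta y\equiv0\bmod t^{n+1}$, then $y'=(y')^q$ modulo $t$, so
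$y\equiv cx_n+b^q\bmod t$ with $c\in\F_q$. The difference $y-cx_n-[t]b$ is then
divisible by $t^2$, and $t^2\tilde A=[t](t\tilde A)$. So we may arrange that
$y=cx_n+[t]b$. Then $\Delta b\equiv0\bmod t^n$, and we conclude by induction.
\end{proof}

The reductions of the $x_n$ give an element
$$
\kappa\in\varprojlim A/A^{q^n}=A[[z]]/(\sigma-z)A[[z]],
$$
where $z$ acts on the left as $\sigma$. It is unique up to $\F_q[[z]]^\times$. We
normalize it so that $d\kappa=\varpi$; then $g\kappa=\chi(g)\kappa$ for $g\in H$.
For a representative $\xi\in A[[z]]$, define a local shtuka $M$ by
\begin{equation}\label{M}
\tau e_0=e_0,\qquad\tau e_1=ze_1+\xi e_0.
\end{equation}
It is independent of the choices up to isomorphism. Since $\kappa\neq0$, its
automorphisms are scalars. So $\End(M)$ descends to $U_E-S$ and is
$H$-equivariant.

\begin{lem}\label{LT}
At each point of $S$ there is a formal coordinate $u$ such that $\End(M)$ is the
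restriction of $\End(M_s)$, where $M_s$ is the local shtuka of the Drinfeld module
$z\mapsto u\tau+\tau^2$. The image of the inertia group under $\chi$ contains
$1+z\F_q[[z]]$.
\end{lem}
\begin{proof}
Since $\omega$ has a double pole, $\Psi(0,0)$ has order one in $t$. So the ring
$k_0[[u,v,t]]/(\Psi)$ equals $k_0[[u,v]]$. It has a semilinear involution $*$
exchanging $u$ and $v$. For a coordinate $y\in k_0[[u,t]]$ put
$$
a=\sum_{i\geq0}\left(y^{q^{2i}}-y^{*q^{2i+1}}\right),
$$
so that $y=a+a^{*q}$. The series $a^*$ vanishes on the branch $v=u^q$, and $a$
vanishes on the other branch of $t=0$. Hence $aa^*=t\epsilon$ with $\epsilon$ a
Hermitian unit. By scaling $y$ we make $\epsilon(0)=1$. Adding $cy^{i+1}t^j$ to
$y$ changes $\epsilon$ by $cy^{i+j}y^{*j}+\bar cy^jy^{*(i+j)}$ and terms of higher
degree. These expressions generate all Hermitian forms, so successive
approximation gives $\epsilon=1$. Renaming $y$ as $u$, we have
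$$
t=aa^*,\qquad u=a+a^{*q},\qquad\Phi u=a^*+a^q.
$$

Consider the Drinfeld module $\psi_t=t+u\tau+\tau^2=(\tau+a)(\tau+a^*)$. The
isogeny $\tau+a^*:\psi\to\Phi^*\psi$ lifts Frobenius. Over the lifting of the
separable closure of $k_0((u))$, the module $\psi[t^n]$ is an extension of
$\fo/t^n$ by the $t^n$-torsion of the Carlitz module. So it has a Kummer class
$y_n$, defined modulo the image of $[t^n]$. The isogeny is the identity on the
quotient and is $[t]$ on the submodule. Hence
$\Phi y_n\equiv[t]y_n\bmod t^{n+1}$. The reduction of $y_1$ is not a $q$-th
power, because the nonzero roots of $uy^q+y^{q^2}$ are inseparable. By Lemma
\ref{ST}, the Kummer class of $M_s$ is therefore a unit multiple of $\kappa$.
This proves the first claim.

Modulo $t$, a point of $\psi$ of exact order $t^{n+1}$ has valuation
$1/(q^{2n+1}(q-1))$, and its $q^{n+1}$-th power is separable. So inertia acts on
the \'etale Tate module through all of $\F_q[[z]]^\times$. Since $\det M_s$ is
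constant, $\chi^{\pm1}$ is the square of this character on inertia.
\end{proof}

A \textit{$\tau$-algebra} on $U_E$ with coefficients in an $\F_q$-algebra $B$ is
an Azumaya algebra $\cA$ of degree two on $U_E\times\Spec(B)$, with an
isomorphism $\tau:\sigma^*\cA\to\cA$. At a closed point $x$, the linear map
$\tau^{\deg x}$ has a trace $a_x=\lambda_x+2+\lambda_x^{-1}\in B$.

\begin{thm}\label{alg}
The algebra $\End(M)[1/z]$, extended over $S$ by Lemma \ref{LT}, comes from a
$\tau$-algebra $\cA$ on $U_E$ with coefficients in $K$.
\end{thm}
\begin{proof}
By Grothendieck's existence theorem, it suffices to extend $M$ over each cusp so
that the matrix of $\tau$ has a pole of bounded order, independent of the power
of $z$. Pass to a finite Galois extension of the local field over which $\chi$ is
unramified, with uniformizer $u$. Let $L'$ be the extension of $L$ cut out by
$\chi\bmod z^n$, and let $\kappa_n\in L'$ represent $\kappa$ modulo $q^n$-th
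powers. The infimum of the pole orders on $\kappa_n^{1/q^n}+L'$ is fixed by a big
group, so it is zero. By (\ref{est}), the polar part of $\kappa$ involves only
monomials $u^{-mp^j}$ with $m\leq c_0$.

Choose $\xi$ so that its polar part contains no $q$-th powers. Then its poles are
bounded. This normalization can be made before trivializing the unramified
character $\chi$. If $(\sigma-z)b$ has bounded poles then so has $b$. Hence the
set of elements of $M$ whose coordinates have bounded poles is Galois stable. It
descends to $E$, and any basis of it gives the required extension.
\end{proof}

\section{$\cD$-elliptic sheaves}\label{s8}

The algebra $\cA$ is defined over a finitely generated field $K_1\subset K$. At a
point of $S$ we have $\tau^2=z$ on $M_s$, so Frobenius acts trivially on $\cA$.
At any other point, $\lambda_x=\chi(\mathrm{Frob}_x)z^{-\deg x}$.

\begin{lem}\label{tr}
Let two $\tau$-algebras on a curve, with the same coefficient field, have the
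same traces. Suppose that some trace is transcendental and that Frobenius is
trivial at some point. Then they are uniquely isomorphic.
\end{lem}
\begin{proof}
Spread out to a finitely generated domain $B$. The fibres at a closed point $b$
of $\Spec(B)$ are projective representations of the fundamental group over a
finite field \cite[4.1.1]{Ka1}. If one of them is reducible or dihedral, the ratio
of its eigenvalues is a tame character of one of finitely many covers of degree
at most two. This character is trivial on a fixed Frobenius element, so it has
bounded order by class field theory. As some $a_x$ is transcendental, this
happens only on a proper closed subset of $\Spec(B)$.

For the other $b$, the two adjoint representations are absolutely irreducible and
have the same traces. So their intertwiners form a line, which contains exactly
one isomorphism of Lie algebras. The poles of an intertwiner at the boundary of
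the curve are bounded independently of $b$, because $\sigma$ multiplies pole
orders by $q$. The intertwiners are thus the kernel of a single map of finite
$B$-modules, and the conclusion passes to the generic point.
\end{proof}

In particular $\gamma^N$ acts on $\cA$ over $K_1$. Let $K_1\to K'$ be an embedding
into a local field. The generic slopes of $\cA\otimes K'$ are $-m,0,0,m$ for some
$m\geq0$. The points at which the slopes are different form a finite invariant
set, so they lie in $S$. Hence either all $a_x$ are integral in $K'$, or no $a_x$
with $x\notin S$ is.

It follows that any two traces are algebraically dependent: otherwise we could
choose the embedding so that exactly one of them is integral. So the traces
generate a global field, and they have poles at finitely many of its places. For
each of these places choose an embedding $K_1\to K'$ inducing it. Enlarge the
fields $K'$ so that they all have the same residue field $k_1\supset k_0$. Let
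$F\subset K$ be the field generated over $\F_p$ by the traces on
$U_E\otimes k_1$, and let $o$ be the place of $F$ induced by $K$.

\begin{thm}\label{leg}
We have $F_o=K$, and the traces on $U_E\otimes k_1$ are integral at every other
place of $F$.
\end{thm}
\begin{proof}
The completion $F_o$ contains each $\lambda_x$ by Hensel's lemma. By the
Chebotarev theorem it contains the values of $\chi$ on the geometric Galois group.
So $F_o=K$ by Lemma \ref{LT}.

Let $K'=k_1((z'))$ be one of the chosen fields, so that $m>0$. We must show that
$K'$ induces $o$ on $F$. Let $\sigma_1=\sigma^f$ be the Frobenius of $k_1$, and
put $\tau_1=\tau^f$ and $\zeta=z'^m$. Over the separable closure $L^s$, the algebra
$\cA\otimes K'$ is the endomorphism algebra of a module
$$
\tau_1e_0=e_0,\quad\tau_1e_1=\zeta e_1+\xi'e_0,\qquad
\xi'\in L^s((z'))/(\sigma_1-\zeta).
$$
The class $\xi'$ is unique up to $K'^\times$. So the Galois group and $\gamma^N$
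act on it through a character $\chi'$.

We first show that $\xi'\neq0$; this is an analogue of a case of de Jong's theorem
\cite{dJ}. Suppose $\xi'=0$, and complete at a point of $S$. The line of slope $m$
in $\cA$ is unique, hence defined over $k((u))((z'))$. Over the separable closure
it has a generator $e$ with $\tau_1e=\zeta e$. Take a basis of $\cA$ over the
principal ideal domain $\mathcal R=k[[u,z']][1/z']$. In this basis
$\sigma_1^n(e)=A_ne$, where the matrices $A_n$ over $\mathcal R$ have bounded
denominators, as all generic slopes are at most $m$. Since $\sigma_1^n$ multiplies
orders by $q^{fn}$, all coefficients of $e$ are integral.

Apply to these coefficients a $k((u))$-linear functional which preserves
integrality and does not kill $e$; it exists by the Hahn--Banach theorem. We see
that the line meets $\mathcal R^4$ in a direct summand of rank one. On this summand
$\tau_1$ is a unit of $\mathcal R$, so its slope at $u=0$ is still $m$. But
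Frobenius is trivial there, a contradiction.

Next comes a rigidity argument in the spirit of \cite{Ch}. Let $\phi$ be the $p$-th
power map and put
$$
\mathfrak E^0=\varprojlim L^s/\phi^nL^s,\qquad
\mathfrak E=\mathfrak E^0[\phi^{-1}].
$$
Then $\mathfrak E$ is a vector space over the skew field $k((\phi))$, which contains
$K$ via $z=\phi^r$. It contains $\kappa$, and it equals
$L^s((\zeta))/(\sigma_1-\zeta)$. Let $\mathrm{pr}$ be the projection of $L^s((z'))$
to $L^s((\zeta))$. The span $\mathfrak W$ of $\kappa$ and $\mathrm{pr}(K'\xi')$ is
finite-dimensional and stable under $\gamma^N$. Put
$\mathfrak W^0=\mathfrak W\cap\mathfrak E^0$. The $k$-space
$\mathfrak W^0/\phi\mathfrak W^0$ has the same dimension as $\mathfrak W$, and $d$
embeds it in the differentials of $L^s$. A power of $\gamma$ acts trivially on it,
so its dimension is one by Lemma \ref{big}(1). Therefore
$$
\mathrm{pr}(b\xi')=\psi(b)\kappa\qquad(b\in K')
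$$
for a nonzero continuous additive map $\psi:K'\to k((\phi))$ with
$\psi(\zeta b)=z^f\psi(b)$.

Apply the Frobenius element $g$ of a point $x\notin S$ of degree $n$ over $k_1$. We
get $\psi(b\chi'(g))=z^{fn}\psi(b)z^{-fn}\chi(g)$, that is,
$$
\psi(b\lambda_x')=\psi(b)\lambda_x,\qquad\lambda_x'=\chi'(g)\zeta^{-n}.
$$
The image of $a_x$ in $K'$ is $\lambda_x'+2+\lambda_x'^{-1}$. Hence
$\psi(ba')=\psi(b)a$ for every $a\in F$ with image $a'\in K'$. If $a'^n\to0$ in
$K'$, then $a^n\to0$ in $K$. So the two places of $F$ coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} when $\fo$ has characteristic $p$]
A $\tau$-algebra whose coefficients contain $\F_q$ is the same as one formed with
products over $\F_p$ and the $p$-th power map. In that form it makes sense to
descend $\cA$ to $F$. Since $K/F$ is separable, $\cA$ specializes to a finite Galois
extension of $F$ with the same traces. By Lemma \ref{tr}, this specialization
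descends to $F$, and its base change to $K$ is $\cA$. From now on $\cA$ has
coefficients in $F$.

Since Frobenius is trivial at $s\in S$, the fibre $\cA_s$ comes from a quaternion
algebra $\bD$ over $F$. Its completion at $o$ is the endomorphism algebra of the
module $\tau^2=z$, which is a division algebra. So $\bD$ is ramified at some other
place $\infty$. Let $D$ be split at $o$ and $\infty$ and have the same invariants as
$\bD$ elsewhere. By \cite[\S\S9--10]{LRS} there is a supersingular $\cD$-elliptic
sheaf $\mathbb E$ of characteristic $o$ over $k$ with endomorphism algebra $\bD$.
For $v\neq o$, its lattices at $v$ are stable under a maximal compact subgroup of
$\bD_v^\times$.

The isomorphisms $\bD\to\cA$ form a torsor on
$(U_E\otimes k)\times_k\Spec(Fk)$ under the adjoint group of $\bD^\times$. The
obstructions to lifting this torsor, and then $\tau$, to the norm one group lie in
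$H^2(\mu_2)$ and $H^1(\mu_2)$ of that scheme. The part $H^1(Fk,\mu_2)$ is removed by
taking the lift trivial along $s$. By the K\"unneth formula, the rest vanishes on a
cover $Y_1\to U_E\otimes k$ composed of \'etale double covers. On $Y_1$ we thus get a
right $\bD$-module $\mathcal P$ of rank one, with $\tau$ and with trivial reduced
norm, such that $\End_{\bD}(\mathcal P)=\cA$. Let $\mathcal W$ be the tensor product
over $\bD$ of $\mathcal P$ with the generic fibre of $\mathbb E$. It has rank four
and a right action of $D$.

We choose lattices in $\mathcal W$ over the generic point of $Y_1$. For $v\neq o$,
the module $\mathcal P_v$ has slope zero by Theorem \ref{leg}. So it is given by a
Galois representation into a compact subgroup of $\bD_v^\times$. Conjugate this
subgroup into the stabilizer of the lattices of $\mathbb E$, and transport those
lattices to $\mathcal W_v$. For almost all $v$ we do this using one fixed model of
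$\mathcal P$. At $o$, the module $\mathcal W_o$ is Morita equivalent to one of rank
two, with endomorphism algebra $\cA\otimes K$ and determinant of slope one. The order
$\End(M)$ defines a lattice in it, and this lattice is a local shtuka.

Let $C_F$ be the curve of $F$. These lattices define reflexive sheaves
$\mathcal E_i$ on the smooth surface $Y_1\times C_F$, which are therefore locally
free. The maps $\mathcal E_i\to\mathcal E_{i+1}$ and
${}^\tau\mathcal E_i\to\mathcal E_{i+1}$ extend to them. Their determinants vanish
only over $\infty$ and $o$, so their cokernels are flat over $Y_1$. The axioms of
\cite[\S2]{LRS} hold over the generic point of $Y_1$ by construction, hence
everywhere. We have obtained a $\cD$-elliptic sheaf on $Y_1$.

Choose a place $I\neq o,\infty$ at which $D$ splits and at which $\cA$ and the action
of $\gamma^N$ have good reduction. Let $Y\to Y_1$ be a component of the cover of
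level-$I$ structures. We get a map $Y\to X^\cD_{I,o}\otimes k$ to a smooth curve. The
local shtuka is nowhere constant to first order: $d\kappa$ has no zeros outside $S$,
and $M_s$ is the universal deformation of its fibre. So the map is \'etale.

Suppose a cusp of $Y$ were sent to a point of $X^\cD_{I,o}$. Then the local shtuka
would extend over it, as the pullback of a universal ordinary or supersingular
deformation. In both cases $(d\kappa)^{q-1}=\omega^{-1}$ would be regular there. But
Lemma \ref{big}(4) applies to the cover defined by $\cA\bmod I$, so $\varpi$ has a
pole of order at least one at each of its cusps. The curve $Y$ is tame over that
cover, so the same holds on $Y$. This contradiction shows that the map is finite.

Finally, take $E'$ containing $E$, $\gamma^NE$ and $E_{[0,N]}$, and take a component
of the pullback of $U_{E'}$ to $Y\times Y$. On it the two pullbacks of $\cA$ are
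isomorphic. So the two pullbacks of $\mathcal P$ differ by a $\tau$-module of rank
one with trivial square. By the K\"unneth formula this module becomes constant on an
\'etale cover $V$ of degree at most two, and it is then trivial by Hilbert's Theorem
90. The two pullbacks of $\mathcal W$ to $V$ are therefore isomorphic. This says that
the two $\cD$-elliptic sheaves on $V$ are isogenous.
\end{proof}

\end{document}
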